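\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[shortlabels]{enumitem}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rmk}[thm]{Remark}
\newtheorem{exmp}[thm]{Example}

\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\cE}{\mathcal{E}}

\title[Symplectic Surgeries and the Kodaira Dimension]
{Symplectic Surgeries along Singularities and the Kodaira Dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Akhmedov and Katzarkov showed that the generalized star relations define symplectic surgeries on $4$-manifolds. We prove that these surgeries never increase the Kodaira dimension $\kappa$, and we find optimal bounds for their effect on the minimal model. The main step is a general theorem. If the complement of a symplectic divisor in a closed symplectic $4$-manifold $X$ embeds symplectically in another one, $X'$, then $\kappa(X)\le\kappa(X')$, and $c_1^2(X_{\min})\le c_1^2(X'_{\min})$ unless $X$ is rational or ruled. This applies to every normal surface singularity and every strong filling of its link. It proves the conjecture of T.-J. Li that rational blowdowns do not decrease $\kappa$. It also shows that the minimal resolution minimizes $2e+3\sigma$ among the minimal strong fillings of a singularity link.
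\end{abstract}

\maketitle

\section{Introduction}

Cut and paste operations have been a main source of symplectic $4$-manifolds since Gompf's work on the symplectic sum \cite{Go} and Symington's proof \cite{Sy} that the rational blowdown of \cite{FS} is symplectic. Many such operations can be read from relations in the mapping class group. The lantern relation gives the rational blowdown of a $(-4)$-sphere \cite{EG}, and the chain relations give the surgeries of \cite{BHM, AKS}. Akhmedov and Katzarkov \cite{AK} studied the generalized star relations (GSR)
\[
(t_{a_0}t_{a_1}\cdots t_{a_{2g+1}})^{2g+1}=t_{b_1}t_{b_2}^{g}t_{b_3},
\]
whose two sides describe a Stein domain $S_g$ and a plumbing $\mathbb{P}_g$. Their main theorem says that the GSR surgery $X\mapsto X_g=(X\setminus S_g)\cup\mathbb{P}_g$ and its reverse are symplectic operations. The corresponding statement for any smoothing of a normal surface singularity follows from the work of Gay and Stipsicz \cite{GaS} and of Park and Stipsicz \cite{PSt}.

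Much less is known about the manifolds that these operations produce, even at the level of the symplectic Kodaira dimension $\kappa$. Symplectic sums along a smooth surface do not decrease $\kappa$. This is due to Usher and Li--Yau in positive genus \cite{U, LY}, see also \cite{LZ}, and to Dorfmeister and Dorfmeister--Li--Wu in genus zero \cite{Do, DLW}. These results cover the GSR surgery for $g=1$, and they are used in \cite{AK} to explain the drop of $\kappa$ in several examples. T.-J. Li conjectured that an arbitrary rational blowdown does not decrease $\kappa$ \cite[Section 3.2.2]{Li15}, and he asked about the star surgeries of \cite{KS}. Park and Shin \cite{PSh} proved that a manifold with a rational blowdown which is rational is itself rational. For affine varieties, McLean \cite{McL} showed that uniruledness is a symplectic invariant.

Our goal is to settle this question for all of these operations at once. Let $v(X)$ denote $c_1^2$ of the minimal model of $X$, and put $v(X)=0$ if $X$ is rational or ruled. Our main result, Theorem~\ref{main}, concerns closed symplectic $4$-manifolds $X_1,\dots,X_r$ and $X'$. It says that if the complements of symplectic divisors in the $X_j$ embed symplectically and disjointly in $X'$, then
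\[
\kappa(X')\ge\max_j\kappa(X_j)\qquad\text{and}\qquad v(X')\ge\sum_j v(X_j).
\]
There is no definiteness or convexity hypothesis, no hypothesis on $b^+$, and no hypothesis on the rest of $X'$. It follows that replacing the resolution of any normal surface singularity by any strong filling of its link decreases neither $\kappa$ nor $v$ (Theorem~\ref{sing}). This proves Li's conjecture. For the GSR surgery we obtain the following strengthening of the theorem of Akhmedov and Katzarkov (Theorem~\ref{gsr}). One always has $\kappa(X_g)\le\kappa(X)$, and
\begin{align*}
v(X)&\ge 2(g-2)^2 &&\text{if } g\ge2,\\
2g(g-1)\le v(X)-v(X_g)&\le g(2g+1) &&\text{if }\kappa(X_g)\ge0.
\end{align*}
All three bounds are attained. We also determine when $X$ is minimal. Finally, Stipsicz \cite{St} and Li and Mak \cite{LM} showed that $2e+3\sigma$ is bounded below on the Stein fillings, respectively the minimal strong fillings, of a contact $3$-manifold. For singularity links we find the exact minimum (Theorem~\ref{fill}).

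The paper is arranged as follows. Section 2 recalls the Kodaira dimension and the facts about holomorphic curves that we use. In Section 3 we study symplectic divisors and construct closed manifolds containing a prescribed singular curve. Section 4 contains the proof of the main theorem. In Section 5 we apply it to surface singularities and to the GSR surgery, and give examples.

\section{Symplectic Kodaira Dimension}

We use real coefficients and identify classes with their Poincar\'e duals. Unless we say otherwise, closed manifolds are connected, and almost complex structures $J$ are compatible with the symplectic form. A \emph{$J$-curve} is a finite, possibly empty, sum $\sum m_jC^j$ of distinct irreducible closed $J$-holomorphic curves with positive integer weights. A \emph{$J$-sphere} is an irreducible curve of geometric genus zero. An \emph{exceptional sphere} is an embedded symplectic sphere of square $-1$, and its class is an \emph{exceptional class}.

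\begin{defn}[see \cite{Li06}]
Let $K$ and $\omega$ be the canonical class and the symplectic class of a minimal model of a closed symplectic $4$-manifold $X$. Then $\kappa(X)=-\infty$ if $K\cdot\omega<0$ or $K^2<0$. Otherwise $\kappa(X)=0$ if $K\cdot\omega=K^2=0$, $\kappa(X)=1$ if $K\cdot\omega>0=K^2$, and $\kappa(X)=2$ if both numbers are positive. No other case occurs.
\end{defn}

\begin{thm}[\cite{Mc90, Mc92, T1, Liu, MS96, Li99}]\label{facts}
Let $X$ be a closed symplectic $4$-manifold.
\begin{enumerate}[(a)]
\item $\kappa(X)=-\infty$ if and only if $X$ is rational or ruled. In that case there is a constant $c$ such that, for every $J$, each point lies on a $J$-sphere of area at most $c$.
\item The set of exceptional classes is a deformation invariant. Each of them is represented by a sum of $J$-spheres for every $J$, and by an embedded $J$-sphere for generic $J$.
\item If $\kappa(X)\ge0$, the exceptional classes are finite in number and pairwise orthogonal. Every smoothly embedded $(-1)$-sphere represents one of them up to sign.
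\item If $\kappa(X)\ge0$, a connected embedded symplectic surface $\Sigma$ with $K_X\cdot\Sigma<0$ is an exceptional sphere.
\item If $b^+(X)>1$, then $K_X$ is represented by a $J$-curve for every $J$.
\end{enumerate}
\end{thm}

We use two more standard facts \cite{Mc91, MS}. First, the class of an irreducible curve which is holomorphic for a tame structure contains a connected embedded symplectic surface. By the adjunction formula, (d) therefore holds for irreducible $J$-curves too. Second, if $J$ is generic on an open set, then every irreducible $J$-curve $C$ of geometric genus $h$ which meets that set has nonnegative index, that is,
\begin{equation}\label{index}
K_X\cdot C\le h-1.
\end{equation}

\begin{defn}
If $\kappa(X)\ge0$ and $E_1,\dots,E_n$ are the exceptional classes, put
\[
M_X=K_X-\sum E_l,\qquad v(X)=M_X^2=c_1^2(X)+n,\qquad \ell(X)=M_X\cdot[\omega].
\]
Thus $M_X$ is the pullback of the canonical class of the minimal model. If $\kappa(X)=-\infty$, put $v(X)=\ell(X)=0$. For disconnected $X$, we add these invariants over the components.
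\end{defn}

\begin{lem}\label{nef}
Suppose that $\kappa(X)\ge0$. Then $M_X\cdot C\ge0$ for every closed curve $C$ which is holomorphic for a tame almost complex structure. If $b^+(X)>1$, then $M_X$ is represented by a $J$-curve for every $J$.
\end{lem}

\begin{proof}
For the first claim we may assume that $C$ is a connected embedded symplectic surface. We use induction on $n$, the case $n=0$ being Theorem~\ref{facts}(d). If $n>0$, choose $J$ making $C$ holomorphic. By (b) and (d) there is a $J$-holomorphic exceptional sphere $e$. If $e=C$, then $M_X\cdot C=0$. Otherwise we move $e$ so that it meets $C$ positively and orthogonally \cite[Lemma 2.3]{Go}, and blow it down. The image of $C$ has at worst an ordinary multiple point, which we smooth. The new surface has the same pairing with the canonical class of the minimal model, so the induction hypothesis applies.

For generic $J$, a curve in the class $K_X$ contains the embedded $J$-sphere in each class $E_l$, because $K_X\cdot E_l<0$. Subtracting these spheres proves the second claim for generic $J$, and compactness gives it for all $J$.
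\end{proof}

\section{Symplectic Divisors}

\begin{defn}
A \emph{symplectic divisor} $D=\bigcup D_i$ is a finite union of closed immersed symplectic surfaces whose only singularities are $\omega$-orthogonal double points. A structure $J$ is \emph{adapted} to $D$ if $D$ is $J$-holomorphic and $J$ is integrable near $D$. When $\kappa(X)\ge0$, we call $D\subset X$ \emph{full} if every exceptional class is a nonnegative combination of the $[D_i]$.
\end{defn}

Adapted structures exist. Indeed, realize the normal bundle of each $D_i$ as a Hermitian holomorphic line bundle with projection $p$, and give it the form $p^*\sigma+\frac i2\partial\bar\partial|w|^2$, where $\sigma$ is an area form of the right total area. This form is K\"ahler near the zero section. If the metric and $\sigma$ are flat near the double points, these bundles can be plumbed. The neighborhood theorem \cite{Sy}, \cite[Theorem 3.1]{GaS} identifies the result with a neighborhood of $D$.

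The next lemma is close to the analysis of exceptional curves in \cite{ES} and \cite[Appendix]{CZ}.

\begin{lem}\label{full}
Let $D\subset X$ be a symplectic divisor, and let $\kappa(X)\ge0$.
\begin{enumerate}[(a)]
\item Adding finitely many pairwise disjoint exceptional spheres to $D$ gives a full divisor.
\item If $D$ is full and $J$ is adapted, there is a sequence of holomorphic blowdowns of a neighborhood of $D$, contracting only components of $D$, such that the total transforms of the contracted curves represent exactly the exceptional classes of $X$.
\end{enumerate}
\end{lem}

\begin{proof}
(a) Let $J$ be generic among the structures making $D$ holomorphic. By \eqref{index} and Theorem~\ref{facts}(c),(d), the $J$-spheres not contained in $D$ are finitely many disjoint exceptional spheres. Move them, keeping $D$ fixed, so that they meet $D$ positively and orthogonally at smooth points. The union is full by Theorem~\ref{facts}(b).

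(b) Let $\pi\colon U\to U_1$ be a maximal sequence of blowdowns of $(-1)$-curves in the successive images of $D$. The total transforms $B_1,\dots,B_r$ are orthogonal, have $K_X\cdot B_l=-1$, and are represented by smooth $(-1)$-spheres. So they are distinct exceptional classes. Suppose that $E$ is another one, written as an effective combination of the $D_i$. Then
\[
K_{U_1}\cdot\pi_*E=\Big(K_X-\sum B_l\Big)\cdot E=-1,
\]
so some component $G$ of $\pi(D)$ has $K_{U_1}\cdot G<0$. By maximality and adjunction, $G^2\ge0$. Hence the effective divisor $\pi^*G$ pairs nonnegatively with every $D_i$, and so with every exceptional class. Lemma~\ref{nef} now gives $K_X\cdot\pi^*G\ge M_X\cdot\pi^*G\ge0$, a contradiction.
\end{proof}

\subsection{Singular points and transverse links}
Write $\C^2\setminus0=\R\times S^3$, with $\omega_0=d(e^s\alpha)$. We will exchange singular points by means of slow transverse isotopies, a device also used in \cite{EtG}. The components of a link are labelled by the branches of the curve.

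\begin{lem}\label{germ}
Let $\Gamma$ be the germ at $0$ of a $J$-holomorphic curve in $(\C^2,\omega_0)$, where $J(0)=i$.
\begin{enumerate}[(a)]
\item For $s\ll0$ the slices $\gamma_s=\Gamma\cap(\{s\}\times S^3)$ are transverse links. Their transverse isotopy class, the \emph{link} of $\Gamma$, is the link of a complex plane curve germ. If $J$ is integrable, it depends only on the complex analytic type of $\Gamma$. It is the positive transverse push-off of a Legendrian link whose components all have rotation number zero.
\item Let $\Gamma_1$ be another such germ, or the cone over a transverse link, and suppose that it has the same link as $\Gamma$. Then $\Gamma_1$ can be changed in an arbitrarily small ball so that it stays embedded and symplectic away from $0$, and equals $\Gamma$ near $0$.
\end{enumerate}
\end{lem}

\begin{proof}
(a) By the theorem of Micallef and White \cite{MW}, \cite[Appendix E]{MS}, we have $\Gamma=\Phi(G)$, where $G$ is a complex curve germ and $\Phi$ is a $C^1$ diffeomorphism with $d\Phi(0)=\mathrm{id}$. If $J$ is integrable, we take a holomorphic chart for $\Phi$. As $x\to0$ in $G$, the angle between $T_xG$ and the line $\C x$ tends to zero. The same then holds for the images of $G$ under $(1-t)\,\mathrm{id}+t\Phi$, uniformly in $t\in[0,1]$. So the slices are transverse links, and $\Gamma$ and $G$ have the same link. Since $GL_2(\C)$ is connected, this argument also shows that analytically equivalent germs have the same link.

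After a linear change of the coordinates $(z,w)$, all tangent lines of $G$ at $0$ are close to $\{w=0\}$. The link is then the closure of the braid $\beta$ traced by the Puiseux roots $w_j(z)$ over a small circle. Each difference $w_j-w_k$ has a leading term $cz^q$ with $q>0$, so its argument increases along the circle. Thus $\beta$ is a positive braid. Draw a positive word for $\beta\Delta^2$, where $\Delta^2$ is the full twist, as a front without cusps in $J^1(S^1)$. Place it $C^1$-close to the standard Legendrian unknot. All components have rotation number zero. Since the unknot has $tb=-1$, the positive transverse push-off is the closure of $\beta$.

(b) Let $\gamma_\tau$ be an isotopy of transverse links, with unit tangent $\dot\gamma$ and normal velocity $V$. The surface $\bigcup_s\{s\}\times\gamma_{\tau(s)}$ is symplectic if
\[
\alpha(\dot\gamma)+\tau'(s)\,d\alpha(V,\dot\gamma)>0.
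\]
For a compact isotopy this holds when $|\tau'|$ is small. For the slices of $\Gamma$ or $\Gamma_1$ below some level $s_0$ it holds whenever $|\tau'|\le2$, by the angle estimate in (a). We now move downwards in $s$. First slow the slices of $\Gamma_1$ to a halt. Then run a transverse isotopy to $\gamma_{s_0}$ slowly. Finally run through the slices of $\Gamma$ at speed at most $2$, until $\tau(s)=s$.
\end{proof}

\subsection{Closed manifolds containing a given curve}
The following construction uses Gompf's idea of making a Lagrangian surface symplectic by perturbing the form \cite{Go}.

\begin{lem}\label{realize}
Suppose that we are given finitely many closed connected oriented surfaces $\Sigma_i$, integers $d_i\ge0$, and reduced complex plane curve germs $G_p$. Assign each branch of each $G_p$ to one of the $\Sigma_i$, so that every $\Sigma_i$ receives a branch. Then there is a closed minimal symplectic $4$-manifold $Q_0$ containing a singular symplectic curve $F=\bigcup F_i$ with the following properties. The normalization of $F_i$ is $\Sigma_i$, and $K_{Q_0}\cdot F_i=d_i$. In Darboux charts at points $p$, the curve $F$ equals $G_p$, with the given assignment of branches, and elsewhere it is embedded. Finally, $b^+(Q_0\setminus F)\ge2$.
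\end{lem}

\begin{proof}
For each $p$ take a standard ball $\{s\le0\}$, and in its boundary the Legendrian link which Lemma~\ref{germ}(a) gives for $G_p$. Let $\Lambda_i$ be the union of the components assigned to $\Sigma_i$. Stabilize one component of $\Lambda_i$ negatively $d_i$ times. This does not change the positive transverse push-offs \cite{EFM}.

Remove from $\Sigma_i$ one disk for each component of $\Lambda_i$. Attach the disk cotangent bundle of the remaining surface $\Sigma_i^\circ$ to the balls along $\Lambda_i$. A handle decomposition of $\Sigma_i^\circ$ relative to its boundary presents this as a sequence of Weinstein handle attachments \cite{We}. The zero section and the radial cones over $\Lambda_i$ form a cycle $L_i$, which is an embedded Lagrangian away from the centers of the balls. For each $i$, attach also a Weinstein $2$-handle along a Legendrian meridian of one component of $\Lambda_i$. This gives classes dual to the $[L_i]$. Use $1$-handles to connect the result and to add a Stein domain with $b^+\ge2$. The resulting Weinstein domain embeds symplectically in a closed minimal symplectic manifold $(Q_0,\omega)$, by \cite{LMa} or \cite[Theorem 1.6]{LM}. The classes $[L_i]$ are linearly independent there.

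Near $\Lambda_i$ choose coordinates $(\theta,y,z)$ with $\alpha=dz+y\,d\theta$ and $\Lambda_i=\{y=z=0\}$. Let $\chi(s)$ be $1$ for $s\le-2$ and $0$ for $s\ge-1$. Let $F_i$ be obtained from $L_i$ by replacing the cones with $\{y=\delta\chi(s),\ z=0\}$, for a small $\delta>0$. Then $\omega|_{F_i}=\delta(e^s\chi)'\,ds\wedge d\theta$ in the balls. This form is positive for $s\le-2$ and is $O(\delta)$ for $-2\le s\le-1$, and $\omega$ vanishes on the rest of $F_i$.

Choose a $2$-form $\sigma$ on $L=\bigcup L_i$ which vanishes for $s\le-3$ and is positive elsewhere. Its pullback by a tubular projection, extended by zero near the centers, is a closed form on a neighborhood of $L$. As the $[L_i]$ are independent, it extends from a smaller neighborhood to a closed form $\eta$ on $Q_0$. Fix a small $\varepsilon>0$, and then take $\delta\ll\varepsilon$. Each $F_i$ is symplectic for $\omega+\varepsilon\eta$, and $Q_0$ is still minimal for this form. Near the center $p$, the form is standard and $\bigcup F_i$ is a cone over the link of $G_p$. By Lemma~\ref{germ}(b) we replace its tip with $G_p$.

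The canonical bundle is trivialized over the balls, and over $\Sigma_i^\circ$ by its Lagrangian tangent planes. The two trivializations differ by the rotation numbers of $\Lambda_i$. So $K_{Q_0}\cdot F_i=0$ when $d_i=0$. Each stabilization lowers $F_i^2$ by one and changes neither the genus nor the singularities. By adjunction, $K_{Q_0}\cdot F_i=d_i$.
\end{proof}

\begin{thm}\label{model}
Let $\Gamma=\bigcup\Gamma_i$ be a nonempty compact $J$-holomorphic curve in a symplectic $4$-manifold $N$, which may be open or disconnected. Let $\cE\subset\Gamma$ be a possibly empty union of components near which $J$ is integrable, and suppose that $\cE$ is the exceptional set of a sequence $\pi$ of holomorphic blowdowns. Let $B_1,\dots,B_n$ be the total transforms of the contracted curves, and put $R=\sum B_l$. Assume that
\[
(K_N-R)\cdot\Gamma_i\ge0\quad\text{for all } i.
\]
Then a neighborhood of $\Gamma$ embeds symplectically in a closed symplectic $4$-manifold $Q$ such that:
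\begin{enumerate}[(a)]
\item $b^+(Q\setminus\Gamma)\ge2$, and the exceptional classes of $Q$ are $B_1,\dots,B_n$;
\item there are disjoint embedded symplectic surfaces $T_i$ with $T_i^2=M_Q\cdot T_i=0$, where $T_i$ meets $\Gamma$ in exactly two smooth points, both on $\Gamma_i$, and does so orthogonally.
\end{enumerate}
\end{thm}

\begin{proof}
Let $r_i\ge0$ be the coefficient of $\Gamma_i$ in $R$. Add to $\Gamma$ two small $J$-holomorphic disks transverse to each $\Gamma_i$ at smooth points, and apply $\pi$. Let $G_p$ be the germs of the resulting curve at its singular points and at the points of $\pi(\cE)$. Where $J$ is not integrable, take a complex germ with the same link. Apply Lemma~\ref{realize} to these germs and to the following surfaces:
\begin{itemize}
\item the normalization of each $\Gamma_i\not\subset\cE$, with degree $(K_N-R)\cdot\Gamma_i$;
\item for every $i$, a surface of genus $r_i+1$ and degree $0$, which receives the two branches given by the disks on $\Gamma_i$.
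\end{itemize}
In $Q_0$ perform the blowups inverse to $\pi$, using K\"ahler forms near the points $p$. The resulting manifold $Q$ contains a curve $\Gamma^*\cup\bigcup T_i$. Here $\Gamma^*$ has the same links of singular points as $\Gamma$, and corresponding components have the same genus and canonical degree. Property (a) holds. Also $M_Q\cdot T_i=0$ and $K_Q\cdot T_i=R\cdot T_i=2r_i$, so $T_i^2=0$.

It remains to match the symplectic forms. By Lemma~\ref{germ}(b), we make $T_i$ orthogonal to $\Gamma_i^*$. Then $T_i$ has a product neighborhood $T_i\times D^2$ which $\Gamma^*$ meets in two disk fibers. Rescale the form on $Q$ so that each $\Gamma_i^*$ has smaller area than $\Gamma_i$. Now inflate along each $T_i$, by adding the pullback of a nonnegative compactly supported $2$-form on $D^2$. This increases the area of $\Gamma_i^*$ by any amount we wish and does not affect the other components. So we can make all the areas agree.

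By Lemma~\ref{germ}(b), we may assume that $\Gamma$ and $\Gamma^*$ are identified by symplectomorphisms near their singular points. As the genera and areas agree, the identification extends to an area preserving map of the smooth parts. As the canonical degrees agree, it extends to the normal bundles. The relative symplectic neighborhood theorem extends it to a neighborhood of $\Gamma$.
\end{proof}

\section{Symplectic Surgeries along Divisors}

\subsection{Motivation and limits of curves}
Our guide is the lower semicontinuity of plurigenera in algebraic geometry \cite{Tak}: in a degeneration, the plurigenera of the components of the special fiber add up to at most those of the general fiber. We will let a curve in the class $M_{X'}$ degenerate to a curve in $X$. The limit is hard to control in a given $X$. But the quantities that we compare turn out to be local near the divisor, so we may replace $X$ by the manifolds of Theorem~\ref{model}.

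In this subsection, $X$ is a closed, possibly disconnected, symplectic $4$-manifold with a symplectic divisor $D$. We fix a symplectic embedding of $X\setminus D$ in a closed connected $(X',\omega')$, and write it as an inclusion. For an open neighborhood $U$ of $D$, put
\[
U'=X'\setminus(X\setminus U).
\]
Given $J$ adapted to $D$, and neighborhoods $U_k$ shrinking to $D$, there are structures $J_k$ on $X'$ which equal $J$ outside $U_k'$. We call $(J_k)$ an \emph{extension} of $J$. Limits of this kind were used for rational curves by McLean \cite{McL}.

\begin{lem}\label{limit}
Let $J$ be adapted to $D$, and let $J_k$ be structures on $X'$ converging to $J$ in $C^\infty_{\mathrm{loc}}(X\setminus D)$. Let $C_k$ be $J_k$-curves of bounded area. Then a subsequence converges on $X\setminus D$, as currents and locally in the Hausdorff sense, to a $J$-curve $C$ in $X$ with no component in $D$. Moreover:
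\begin{enumerate}[(a)]
\item $\omega(C)\le\liminf\omega'(C_k)$.
\item If the $C_k$ lie in a fixed class, and $B\in H^2(X)$ has the same restriction to $X\setminus D$ as that class, then $[C]-B$ is a linear combination of the $[D_i]$.
\item If the $C_k$ are spheres, then so are the components of $C$.
\end{enumerate}
\end{lem}

\begin{proof}
By Gromov compactness for currents \cite[Proposition 3.3]{T2}, a subsequence converges to a weighted $J$-holomorphic subvariety of $X\setminus D$ which satisfies (a). Since $J$ is integrable near $D$ and the area is finite, its closure is a $J$-curve by Bishop's theorem \cite{Bi}. In (b), the class $[C]-B$ vanishes on all closed $2$-forms with compact support in $X\setminus D$, so it comes from $H_2(D)$.

For (c), suppose that a component of weight $m$ has positive genus. Take a subsurface of genus one in its smooth part, away from $D$ and the other components. On it choose compactly supported closed $1$-forms $\xi,\zeta$ with $\int\xi\wedge\zeta=1$. Pull them back to a tubular neighborhood and cut them off in the normal direction. For large $k$, the curve $C_k$ misses the supports of $d\xi$ and $d\zeta$. Both forms then pull back to closed forms on $S^2$, so $\int_{C_k}\xi\wedge\zeta=0$. But these integrals converge to $m$.
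\end{proof}

For the rest of this subsection, we assume that \emph{all components of $X$ have $\kappa\ge0$, and that $D$ is full and nonempty.}

\begin{lem}\label{local}
We have $\kappa(X')\ge0$. For every neighborhood $U$ of $D$, the exceptional classes of $X'$ are represented by disjoint exceptional spheres in $U'$.
\end{lem}

\begin{proof}
We may assume that $U\ne X$. Choose an adapted $J$ which is generic outside a compact neighborhood of $D$ in $U$. A $J$-sphere $C$ which meets $X\setminus U$ has $K_X\cdot C<0$ by \eqref{index}. But $K_X\cdot C\ge M_X\cdot C\ge0$, since $D$ is full and $C\not\subset D$. So there is no such sphere.

Take generic structures $J_k$ on $X'$ converging to $J$ on $X\setminus D$. By Lemma~\ref{limit}, for any given area bound and all large $k$, the $J_k$-spheres within that bound miss $X\setminus U$. Both claims now follow from Theorem~\ref{facts}(a)--(c).
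\end{proof}

Suppose that a neighborhood $U$ of $D$ embeds symplectically in a closed manifold $Q$ with $\kappa(Q)\ge0$, in which $D$ is also full. Gluing along $U\setminus D$, we obtain a closed connected symplectic manifold
\[
Q'=(Q\setminus D)\cup U'.
\]

\begin{lem}\label{transplant}
There are disjoint exceptional spheres in $U'$ which represent all the exceptional classes of both $X'$ and $Q'$. Moreover,
\[
v(X')-v(X)=v(Q')-v(Q),\qquad \ell(X')-\ell(X)=\ell(Q')-\ell(Q).
\]
\end{lem}

\begin{proof}
Lemma~\ref{local} applies to $X'$ and to $Q'$. For each of them, the number of exceptional classes is therefore the largest number of disjoint exceptional spheres in $U'$. This proves the first claim. In the same way, one collection of spheres in $U$ represents the exceptional classes of both $X$ and $Q$. Finally, by Chern--Weil theory, the changes in $K^2$ and in $K\cdot[\omega]$ caused by replacing $U$ with $U'$ are the same for $X$ and for $Q$.
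\end{proof}

The key point is that the canonical degree, like the area, cannot increase in the limit.

\begin{lem}\label{degree}
Let $(J_k)$ be an extension of an adapted $J$, and let $C_k\to C=\sum m_jC^j$ as in Lemma~\ref{limit}. Suppose that each $C^j$ meets an open set on which $J$ is integrable. Then $M_{X'}\cdot C_k\ge M_X\cdot C$ for large $k$.
\end{lem}

\begin{proof}
Put $\Gamma=D\cup\bigcup C^j$ and $d_j=M_X\cdot C^j\ge0$. We will twist the normal bundle of $C^j$ until this degree becomes zero, and then apply Lemma~\ref{nef} in a new closed manifold.

On each $C^j$ choose $d_j$ smooth points of $\Gamma$ near which $J$ is integrable. At these points take disjoint holomorphic charts $(z,w)$, $|z|<3$, away from $D$, in which $\Gamma=\{w=0\}$. Let $N$ be a neighborhood of $\Gamma$ which meets each chart in $\{|w|<\varepsilon\}$. Form $N^\flat$ by deleting $\{|z|\le1\}$ in each chart and gluing in
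\[
\{(z,w'):\ |z|<2,\ |w'|<\varepsilon\max(1,|z|)\}
\]
by $w'=zw$ over $1<|z|<2$. The formula $(z,w)\mapsto(z,zw)$, extended by the identity, defines a holomorphic map $h\colon N\to N^\flat$. It carries $\Gamma$ isomorphically onto a curve $\Gamma^\flat$. Its Jacobian vanishes simply along the union $\Delta$ of the disks $\{z=0\}$, so
\begin{equation}\label{jacobian}
h^*K_{N^\flat}=K_N-[\Delta].
\end{equation}

Near $\Gamma^\flat$ there is a taming symplectic form which equals $\omega$ outside the new charts. To see this, write $\omega=p^*\sigma+d\mu$ over $1<|z|<2$, where $p(z,w')=z$, $\sigma=\omega|_\Gamma$, and $\mu$ vanishes at the points of $\Gamma$. Let $\mu_0$ be the radial primitive of the area form of the $w'$-plane, and let $\chi(|z|)$ increase from $0$ to $1$ within the annulus. The closed form $p^*\sigma+d(\chi\mu+(1-\chi)\mu_0)$ is, along $\Gamma^\flat$, a convex combination of taming forms. In particular $\Gamma^\flat$ is symplectic. It is holomorphic for a compatible structure which equals $J$ outside the new charts.

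Let $\cE\subset D$ and $R$ be given by Lemma~\ref{full}(b), so that $M_X=K_X-R$. The class $K_{N^\flat}-R$ is nonnegative on the $D_i$ by Lemma~\ref{nef}, and it vanishes on each $h(C^j)$ by \eqref{jacobian}. So Theorem~\ref{model} embeds a neighborhood of $\Gamma^\flat$ in a closed manifold $Q$ in which $D$ is full. Shrink $N$ so that $h$ maps into this neighborhood. Choose a neighborhood $U\subset N$ of $D$ which misses the charts, and form $Q'$. Then $h$ extends by the identity of $U'$ to a map $h\colon N'\to Q'$.

For large $k$, we have $J_k=J$ on the charts, $C_k\subset N'$, and $C_k\cdot\Delta=\sum m_jd_j$. Thus $h(C_k)$ is holomorphic for a tame structure on $Q'$. As in \eqref{jacobian},
\[
K_{Q'}\cdot h(C_k)=K_{X'}\cdot C_k-M_X\cdot C.
\]
The exceptional spheres given by Lemma~\ref{transplant} lie in $U'$, where $C_k$ and $h(C_k)$ coincide. Subtracting their intersection numbers from both sides and using Lemma~\ref{nef}, we obtain
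\[
0\le M_{Q'}\cdot h(C_k)=M_{X'}\cdot C_k-M_X\cdot C.\qedhere
\]
\end{proof}

\subsection{The main theorem}

\begin{thm}\label{main}
Let $X_1,\dots,X_r$ and $X'$ be closed connected symplectic $4$-manifolds, and let $D$ be a symplectic divisor in $X=X_1\sqcup\dots\sqcup X_r$. If $X\setminus D$ embeds symplectically in $X'$, then
\[
\kappa(X')\ge\max_j\kappa(X_j),\qquad v(X')\ge\sum_jv(X_j),\qquad \ell(X')\ge\sum_j\ell(X_j).
\]
\end{thm}

\begin{proof}
Discard the $X_j$ with $\kappa=-\infty$. If none is left, there is nothing to prove. By Lemma~\ref{full}(a), we may enlarge $D$ so that it is full. If it is still empty, then $X=X'$. Otherwise Lemma~\ref{local} gives $\kappa(X')\ge0$. The inequality for $\kappa$ will then follow from the other two.

By Lemmas~\ref{nef} and~\ref{full}(b), Theorem~\ref{model} applies to $\Gamma=D$. By Lemma~\ref{transplant}, we may replace $(X,X')$ with the resulting pair $(Q,Q')$. So we assume that $X$ is connected, that $b^+(X')\ge2$, and that $X$ contains a symplectic divisor $D\cup T$, where $T=\bigcup T_i$ and
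\[
T_i\cdot D_j=2\delta_{ij},\qquad T_i\cdot T_j=0,\qquad M_X\cdot T_i=0.
\]
Choose $J$ adapted to $D\cup T$ and generic outside a closed regular neighborhood $O$ of $D\cup T$. Let $(J_k)$ be an extension of $J$ from $X\setminus D$ to $X'$. By Lemma~\ref{nef} there are $J_k$-curves $C_k$ in the class $M_{X'}$. Let $C=\sum m_jC^j$ be a limit.

By Lemma~\ref{local}, both $M_{X'}$ and $M_X$ restrict to the canonical class of $X\setminus D$. So Lemma~\ref{limit}(b) gives
\[
[C]=M_X+\sum x_i[D_i].
\]
As $T_i$ is $J$-holomorphic of square zero, we have $2x_i=C\cdot T_i\ge0$. Hence
\begin{equation}\label{twoineq}
\ell(X')\ge\omega(C)\ge\ell(X),\qquad M_X\cdot C\ge M_X^2=v(X).
\end{equation}

To apply Lemma~\ref{degree}, we must separate off the components $C^j$ which miss $D\cup T$. Such a component is not contained in $O$, since it has positive area and the intersection form of $O$ is nondegenerate. So \eqref{index} and the adjunction inequality give $K_X\cdot C^j\le(C^j)^2$. As $C^j$ misses $D$, we also have $C\cdot C^j=M_X\cdot C^j=K_X\cdot C^j\ge0$. Therefore
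\[
(m_j-1)(C^j)^2+\sum_{l\ne j}m_l\,C^l\cdot C^j\le0.
\]
All terms are nonnegative, so $C^j$ is disjoint from the other components.

Write $C=C^{(1)}+C^{(2)}$, where $C^{(2)}$ collects the components just considered. For large $k$ there is a corresponding splitting $C_k=C_k^{(1)}+C_k^{(2)}$. The second part stays in a compact subset of $X\setminus D$, so $M_{X'}\cdot C_k^{(2)}\to M_X\cdot C^{(2)}$. Lemma~\ref{degree} applies to the first part. Hence $v(X')=M_{X'}\cdot C_k\ge M_X\cdot C$, and \eqref{twoineq} completes the proof.
\end{proof}

\begin{rmk}
The hypothesis of Theorem~\ref{main} is part of the definition of a generalized symplectic sum \cite{Sy}, \cite[Section 4.1]{AK}. So the theorem applies to all such sums, including the $3$-fold sums used in \cite{AK}. A smooth embedding would not be enough. A logarithmic transform of multiplicity $p\ge2$ on an elliptic $K3$ surface has $\kappa=1$, and the complement of its multiple fiber embeds smoothly in the $K3$ surface.
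\end{rmk}

\section{Surgeries along Singularities and the Generalized Star Relations}

\subsection{Normal surface singularities}
Let $Y$ be a closed symplectic $4$-manifold, and let $D\subset Y$ be a connected negative definite symplectic divisor with embedded components. By \cite[Theorem 1.2]{GaS}, it has a convex neighborhood $P$. By \cite{PSt}, the boundary $\partial P$ is contactomorphic to the link of a normal surface singularity with this resolution graph. Let $W$ be any connected strong symplectic filling of $\partial P$, and choose any gluing contactomorphism. After rescaling $W$ and inserting a piece of the symplectization, we obtain a symplectic manifold
\[
X=(Y\setminus P)\cup W,
\]
well defined up to deformation. One passes from a manifold containing $W$ to a manifold containing $P$ in the same way, and the two operations are inverse up to deformation.

\begin{thm}\label{sing}
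We have $\kappa(Y)\le\kappa(X)$ and $v(Y)\le v(X)$. If $\kappa(Y)\ge0$ and both $Y$ and $W$ are minimal, then $X$ is minimal.
\end{thm}

\begin{proof}
The Liouville field of \cite[Proposition 3.2]{GaS} is defined on all of $P\setminus D$. Near $D_i$, its time $t$ flow multiplies $r^2/2+z_i$ by $e^t$, where $r$ is the normal radius and $z_i>0$ is a constant. So it reaches $D$ in bounded negative time, and $P\setminus D$ embeds in a bounded piece $[-T,0]\times\partial P$ of the symplectization. If $W$ is scaled down enough, the neck of $X$ contains this piece. Then $Y\setminus D$ embeds symplectically in $X$, and Theorem~\ref{main} applies.

If $Y$ is minimal with $\kappa(Y)\ge0$, then $D$ is full. By Lemma~\ref{local}, any exceptional class of $X$ is represented by a sphere in $W$ with a collar attached. But a minimal strong filling contains no smooth $(-1)$-sphere \cite[Proposition 3.1]{LM}.
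\end{proof}

\begin{exmp}
Taking for $W$ a rational homology ball, we see that no symplectic rational blowdown decreases $\kappa$. This is Li's conjecture \cite{Li15}. The same holds for the star surgeries of \cite{KS}. Taking for $W$ the Stein domain of a chain relation, we see that unchaining never increases $\kappa$, as conjectured in \cite[Section 3]{BHM}. For the standard gluing map the reverse of unchaining is a symplectic sum, so that case also follows from \cite{U, LY}.
\end{exmp}

\begin{thm}\label{fill}
Let $P_{\min}$ be the minimal resolution of a normal surface singularity, and let $W$ be a minimal strong symplectic filling of the link with its canonical contact structure. Then
\[
2e(W)+3\sigma(W)\ge2e(P_{\min})+3\sigma(P_{\min}).
\]
If the singularity is rational, then $b_2(W)\le b_2(P_{\min})$.
\end{thm}

\begin{proof}
Take the graph of a good resolution, obtained from $P_{\min}$ by $n$ blowups, and let $D$ be the divisor in the corresponding K\"ahler plumbing. The canonical class of $P_{\min}$ is nonnegative on its compact curves. So Theorem~\ref{model} embeds a convex neighborhood $P$ of $D$ in a closed manifold $Y$ with $\kappa(Y)\ge0$, which has exactly $n$ exceptional classes and in which $D$ is full. As in the previous proof, $X=(Y\setminus P)\cup W$ is minimal. Hence $c_1^2(X)=v(X)\ge v(Y)=c_1^2(Y)+n$. By the additivity of $e$ and $\sigma$, this is the first claim.

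The link of a rational singularity is an L-space \cite{Ne}, so $W$ is negative definite \cite[Theorem 1.4]{OS}. The left side of the inequality is then at most $2-b_2(W)$, and the right side equals $2-b_2(P_{\min})$.
\end{proof}

\subsection{The GSR surgery}
The plumbing $\mathbb{P}_g$ of \cite{AK} is a neighborhood of a linear chain $D=D_0\cup\dots\cup D_{g-1}$. Here $D_0$ has genus $g$ and square $-3$, and the other components are $(-2)$-spheres. The curves $a_0,\dots,a_{2g+1}$ in the generalized star relation are the vanishing cycles of the simple curve singularity $xy^2+x^{2g+1}$, of type $\mathsf{D}_{2g+2}$. So $S_g$ is, up to Stein deformation, the Milnor fiber of the weighted homogeneous polynomial
\[
f_g=xy^2+x^{2g+1}+z^{2g+1},
\]
with the Lefschetz fibration obtained by perturbing the projection to $z$. In particular $c_1(S_g)=0$. We perform the GSR surgery by convex gluing, as above.

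\begin{lem}\label{affine}
For $g\ge2$ there is a projective surface $V_g$, with a K\"ahler form and a symplectic divisor $D_\infty$, such that $V_g\setminus D_\infty$ and $S_g$ embed symplectically in each other after rescaling. We have $\kappa(V_g)\ge0$, $v(V_g)=2(g-2)^2$ and $b^+(S_g)\ge g(g-1)$.
\end{lem}

\begin{proof}
Let $V_g$ be a normal crossing compactification of the affine surface $\{f_g=1\}$. The divisor at infinity $D_\infty$ supports an effective ample divisor, with defining section $\tau$. Choose a metric whose curvature is a K\"ahler form, and modify it near the nodes so that the branches of $D_\infty$ are orthogonal. The gradient of $\varphi=-\log\|\tau\|$ is, up to a constant factor, a Liouville field on $V_g\setminus D_\infty$. A large sublevel set of $\varphi$ is a Liouville domain, whose completion depends only on the affine variety \cite[Section 4b]{Se}. Since $f_g$ is weighted homogeneous, it is the completion of $S_g$.

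Near $D_\infty$ we have $|d\varphi|\ge c\,e^{c'\varphi}$ for some $c,c'>0$. So the gradient flow reaches $D_\infty$ in bounded time, and $V_g\setminus D_\infty$ is relatively compact in the completion. The Liouville flow now gives both embeddings.

Putting $u=xy$ shows that $V_g$ is birational to the double plane
\[
u^2=x(1-x^{2g+1}-z^{2g+1}).
\]
Its branch curve has degree $2g+2$ and only nodes. The canonical bundle of its minimal resolution is thus the pullback of $\mathcal{O}(g-2)$. This gives $\kappa\ge0$, $v=2(g-2)^2$ and $p_g=g(g-1)/2$. The real parts of the holomorphic $2$-forms span a positive definite subspace of dimension $2p_g$ orthogonal to the components of $D_\infty$, which proves the last claim.
\end{proof}

\begin{thm}\label{gsr}
Let $X$ be a closed symplectic $4$-manifold containing $S_g$, and let $X_g\supset D$ be the result of the GSR surgery.
\begin{enumerate}[(a)]
\item $\kappa(X_g)\le\kappa(X)$.
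\item If $g\ge2$, then $\kappa(X)\ge0$ and $v(X)\ge2(g-2)^2$. Equality holds for $X=V_g$.
\item If $g\ge2$ or $\kappa(X_g)\ge0$, then $X$ is minimal if and only if $X_g\setminus D$ contains no exceptional sphere.
\item If $\kappa(X_g)\ge0$, then
\[
2g(g-1)\le v(X)-v(X_g)\le g(2g+1),
\]
and every integer in this range occurs.
\end{enumerate}
\end{thm}

\begin{proof}
Part (a) is a case of Theorem~\ref{sing}. Part (b) follows from Theorem~\ref{main} and Lemma~\ref{affine}. For the rest put $Y=X_g$, and arrange that $Y\setminus D\subset X$ as in the proof of Theorem~\ref{sing}.

(c) An exceptional sphere in $Y\setminus D$ is also one in $X$. For the converse, put
\[
Z=\sum_{i=0}^{g-1}(g-i)D_i,\qquad H=K_Y+Z.
\]
Since $K_Y\cdot D_0=2g+1$ and $K_Y\cdot D_i=0$ for $i\ge1$, we have $H\cdot D_i=0$ for all $i$. As $c_1(S_g)=0$, the class $K_X$ is represented by a closed $2$-form $\vartheta$ with compact support in $Y\setminus D$. In $Y$, the class $[\vartheta]$ is orthogonal to the $D_i$ and differs from $K_Y$ by a combination of them. So $[\vartheta]=H$, and we recover the formula of \cite{AK}
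\begin{equation}\label{c1}
c_1^2(X)=H^2=c_1^2(Y)+g(2g+1).
\end{equation}

Fix an adapted $J$ on $Y$ and an extension $(J_k)$ to $X$. Suppose that $X$ has an exceptional class, and let $C$ be a limit of $J_k$-curves in that class. Then $H\cdot C=\int_C\vartheta=-1$. So some component $G\not\subset D$ has
\begin{equation}\label{neg}
K_Y\cdot G+Z\cdot G<0,
\end{equation}
and in particular $K_Y\cdot G<0$. We claim that $G$ is an exceptional sphere. If $\kappa(Y)\ge0$, this is Theorem~\ref{facts}(d). If $g\ge2$, then $b^+(X)>1$. A limit $C'$ of $J_k$-curves in the class $K_X$ gives $H=[C']+A$, where $A$ is a combination of the $D_i$. We have $A\cdot D_i=-C'\cdot D_i\le0$ for all $i$. Since $D$ is negative definite, the coefficients of $A$ are nonnegative \cite[Lemma 3.3]{GaS}. Hence $H\cdot G<0$ forces $G^2<0$, and the claim follows from adjunction. Now \eqref{neg} gives $Z\cdot G=0$, so $G$ misses $D$.

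(d) An exceptional sphere in $Y\setminus D$ can be blown down in both $X$ and $Y$, without changing $v$. So we may assume that there is none. Then $X$ is minimal by (c), and \eqref{c1} gives
\begin{equation}\label{gain}
v(X)-v(Y)=g(2g+1)-n,
\end{equation}
where $n$ is the number of exceptional classes of $Y$. We must show that $n\le3g$.

Make $D$ full by adding disjoint exceptional spheres $e_1,\dots,e_s$. Each of them meets $D$. Let $\cE$ be the curve contracted in Lemma~\ref{full}(b), and let $R$ be the sum of the total transforms. Then $R$ is effective with support $\cE$. The curve $\cE$ has $n$ components, contains all the $e_j$, and does not contain $D_0$. By Lemma~\ref{nef},
\[
R\cdot D_0\le2g+1,\qquad R\cdot D_i\le0\quad(i\ge1).
\]
If no $e_j$ meets the chain $D_1\cup\dots\cup D_{g-1}$, then $\cE=\bigcup e_j$ and $n=s\le R\cdot D_0\le2g+1$. Otherwise the inequalities $R\cdot D_i\le0$ force the whole chain into $\cE$. As $\cE$ is negative definite, only one $e_j$ meets the chain. The other $s-1$ meet $D_0$, and so does $D_1$. Hence $s\le R\cdot D_0\le2g+1$, and $n=s+g-1\le3g$. The next example realizes all values of $n$.
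\end{proof}

\begin{exmp}
For $0\le n\le2g+1$, plumb $n$ disjoint $(-1)$-spheres to $D_0$, and let $\cE$ be their union. For $g\ge2$ and $2g+1<n\le3g$, plumb one $(-1)$-sphere to $D_{g-1}$ and $n-g$ others to $D_0$, and let $\cE$ consist of all components except $D_0$. In both cases $\cE$ is contracted by $n$ blowdowns, and the hypothesis of Theorem~\ref{model} holds. We obtain a closed manifold $Y\supset D$ with $\kappa(Y)\ge0$ and exactly $n$ exceptional classes. Each of them pairs nontrivially with some $D_i$, so $Y\setminus D$ contains no exceptional sphere. The reverse GSR surgery on $Y$ gives a manifold $X$ which satisfies \eqref{gain}.
\end{exmp}

\begin{exmp}
By Theorem~\ref{gsr}(b), the GSR surgery of type $g\ge3$ can be performed only on manifolds with $\kappa=2$. By (d), if $g\ge2$ and $v(X)<2g(g-1)$, then $X_g$ is rational or ruled, whatever the embedding of $S_g$ and the gluing map. This applies to $X=V_g$, and for $g=2$ to every $X$ with $\kappa(X)\le1$.
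\end{exmp}

\end{document}
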